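\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\NG}{\mathbb{NG}}
\newcommand{\GS}{\mathbb{GS}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ball}{\operatorname{Ball}}

\begin{document}
\title[Nonseparable and equivariant embedding theorems]{Nonseparable and equivariant analogs of Kirchberg's embedding theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lupini proved that the separable nuclear operator spaces are the completely contractive retracts of the Gurarij operator space $\NG$. We show that a nuclear operator space of any density is a retract of a Gurarij operator space of the same density, functorially, and hence equivariantly for all group actions. We then determine when the companion embedding theorem for exact spaces extends. Its equivariant form holds for a second countable locally compact group if and only if the group is exact. Its nonseparable form is false: there is an exact C*-algebra of density $\aleph_1$ that embeds into no nuclear operator space, and so into no nuclear C*-algebra. Moreover there is no universal nuclear or exact C*-algebra of density $2^{\aleph_0}$. The same results hold for operator systems.
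\end{abstract}

\maketitle

\section{Introduction}

By Kirchberg's embedding theorems, a separable C*-algebra is exact when it embeds into the Cuntz algebra $\mathcal{O}_2$, and nuclear when it embeds as the range of a contractive projection, and only then; see \cite{KP} and \cite[Theorems 6.3.11 and 6.3.12]{Ro}. For operator spaces the role of $\mathcal{O}_2$ is taken by Oikhberg's \emph{Gurarij operator space} $\NG$ \cite{Oi}. Its subspaces are the separable $1$-exact operator spaces \cite{L16}. The main theorem of Lupini's paper \cite{L15} says that its completely contractive retracts are the separable nuclear operator spaces.

Lupini later showed that the projection can be chosen universal in the sense of Rota \cite{L18}. He also embedded every nonzero separable $M_n$-space, that is, a subspace of some $C(K,M_n)$, into $\NG$ in such a way that the action of its automorphism group extends \cite[Theorem 1.1(5)]{L16}. The model for this result is Ben Yaacov's theorem on the Gurarij Banach space \cite{BY}. All these theorems concern separable spaces, and the equivariant ones need a bound on the size of the matrices.

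Our first result removes both restrictions. An operator space $X$ of any density, with a continuous action of any topological group, is nuclear if and only if it is an equivariant completely contractive retract of a Gurarij operator space of the same density; see Theorem \ref{T:nuclear}. The Gurarij space, the embedding, and the projection depend functorially on $X$. For separable $X$ the Gurarij space is $\NG$, and the case of the trivial group is the theorem of \cite{L15}.

One would like the embedding theorem for exact spaces to hold in the same generality. We prove that it does not. There is an exact C*-algebra of density $\aleph_1$, acting on a separable Hilbert space, that has no completely isometric embedding into any nuclear operator space; see Theorem \ref{T:aleph1}. In particular \emph{an exact C*-algebra need not be a subalgebra of a nuclear C*-algebra}. This settles a problem listed as open by Farah, Hirshberg, and Vignati \cite[\S 6]{FHV}. No additional set-theoretic axiom is used, and the density is the least possible.

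For separable spaces we find the precise range of the equivariant exact embedding theorem. A second countable locally compact group $G$ is exact if and only if every action of $G$ on a separable $1$-exact operator space embeds into an action on $\NG$; see Theorem \ref{T:exact}. The counterexample for a nonexact group is again a C*-algebra. Both counterexamples come from one construction with graphs of large degree and large girth. The algebra is exact because small pieces of the graphs are forests, while a nuclear embedding would contradict a count of the edges.

In Theorem \ref{T:nuclear} the target depends on $X$, and this cannot be avoided. A single action of $G$ on $\NG$ serves all separable nuclear spaces exactly when $G$ is compact. If $\kappa=\kappa^{\aleph_0}$, for instance if $\kappa=2^{\aleph_0}$, then no $1$-exact operator space of density $\kappa$ contains all nuclear C*-algebras of density at most $\kappa$; see Theorem \ref{T:universal}. It was proved in \cite{FHV} that, consistently, there is no universal nuclear C*-algebra of density $\aleph_1$, and likewise for $2^{\aleph_0}$. It was asked there whether a universal nuclear or exact C*-algebra of density $\aleph_1$ can exist. Our theorem excludes this under the Continuum Hypothesis. We do not decide that question when the Continuum Hypothesis fails.

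The paper has three further sections. Section \ref{S:nuclear} recalls the background on operator spaces and proves the nuclear embedding theorem. Section \ref{S:exact} deals with exact spaces. Exact groups are treated in Subsection \ref{Sub:groups}, the construction with graphs in Subsections \ref{Sub:graphs} and \ref{Sub:obstruction}, its applications in Subsections \ref{Sub:aleph1} and \ref{Sub:exact}, and universality in Subsection \ref{Sub:universal}. Section \ref{S:systems} lists the changes needed for operator systems.

\section{Nuclear operator spaces}\label{S:nuclear}

\subsection{Background on operator spaces}

Operator spaces are complete, maps between them are linear, and an \emph{embedding} is a complete isometry. The \emph{density} of a space is the least infinite cardinal that bounds the size of a dense subset. We use two standard facts \cite[Theorems 8.2 and 8.4]{Pa}. A complete contraction from a subspace of an operator space into $B(H)$ extends to a complete contraction on the whole space (Wittstock's theorem). A complete contraction $M_q\to B(H)$ has the form $a\mapsto W_1^*\sigma(a)W_2$, where $\sigma$ is a $*$-representation and $W_1,W_2$ are contractions.

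An operator space $X$ is \emph{$1$-exact} if each finite-dimensional $E\subset X$ admits, for each $\delta>0$, an injective complete contraction $\iota:E\to M_q$ with $\|\iota^{-1}\|_{cb}\le1+\delta$. It is \emph{nuclear} if $id_X$ is a pointwise limit of compositions of complete contractions $X\to M_q\to X$. The convergence is then uniform on compact sets, and holds in the cb norm on finite-dimensional subspaces. Nuclear spaces are $1$-exact. Exact C*-algebras are $1$-exact, and nuclear C*-algebras are nuclear operator spaces \cite[Chapter 14]{ER}. Nuclearity passes to finite $\infty$-sums, to ranges of completely contractive projections, and, by Wittstock's theorem, to closures of increasing unions. For the permanence properties of exact and nuclear C*-algebras we refer to \cite{BO}.

\begin{lemma}\label{L:basic}
Let $C$ be a compact subset of an operator space $X$, and let $\varepsilon>0$.
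\begin{enumerate}
\item Suppose that $X\subset Y$, that $N$ is nuclear, and that $\gamma:X\to N$ is a complete contraction. Then some complete contraction $Y\to N$ is within $\varepsilon$ of $\gamma$ on $C$.
\item If $X\subset B(H)$ is $1$-exact, there are complete contractions $\varphi:X\to M_q$ and $\psi:M_q\to B(H)$ with $\|\psi\varphi(x)-x\|\le\varepsilon$ for $x\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), approximate $id_N$ on $\gamma(C)$ through $M_q$, and extend the resulting map $X\to M_q$ to $Y$. For (2), let $E$ be spanned by a fine finite net of $C$, take $\iota$ as above with $\delta$ small, and extend $\iota$ and $(1+\delta)^{-1}\iota^{-1}$.
\end{proof}

We use Oikhberg's definition without the requirement of separability. A $1$-exact space $Z$ is \emph{Gurarij} if, for all finite-dimensional $1$-exact spaces $E\subset F$ and all $\varepsilon>0$, each embedding $E\to Z$ has an injective extension $g:F\to Z$ with $\|g\|_{cb}\|g^{-1}\|_{cb}\le1+\varepsilon$. Up to complete isometry, $\NG$ is the only separable Gurarij space. It is nuclear, and all separable $1$-exact spaces embed into it \cite[Theorem 1.1]{L16}.

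For a topological group $G$, a \emph{$G$-space} is an operator space on which $G$ acts by complete isometries with norm continuous orbit maps.

\subsection{A functorial construction}

The following construction is a variant of the iterations of universal C*-algebras and ternary rings of operators in \cite{KW} and \cite{L16}. Here each stage is kept as a direct summand of the next. This provides the projection, and removes the need for a bound on matrix sizes.

Let $X$ be an operator space and set $X_0=X$. Given $X_n$, let $K_n$ be the set of complete contractions $X_n\to M_{n+1}$, which is compact in the topology of pointwise convergence. Put
\[
X_{n+1}=X_n\oplus_\infty C(K_n,M_{n+1}).
\]
We identify $X_n$ with a subspace of $X_{n+1}$ through the embedding $x\mapsto(x,\widehat x)$, where $\widehat x(\chi)=\chi(x)$. Let $\cG(X)$ be the completion of $\bigcup_nX_n$, and let $\eta_X:X\to\cG(X)$ be the inclusion. The first coordinate maps of
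\begin{equation}\label{E:sum}
X_n=X\oplus_\infty C(K_0,M_1)\oplus_\infty\cdots\oplus_\infty C(K_{n-1},M_n)
\end{equation}
are compatible with the inclusions. They define a complete contraction $\pi_X:\cG(X)\to X$ with $\pi_X\eta_X=id_X$.

\begin{lemma}\label{L:functor}
The spaces $X$ and $\cG(X)$ have the same density. Each complete contraction $u:X\to Y$ induces a complete contraction $\cG(u):\cG(X)\to\cG(Y)$ with $\cG(u)\eta_X=\eta_Yu$ and $\pi_Y\cG(u)=u\pi_X$. The assignment $u\mapsto\cG(u)$ preserves identities and compositions, and is continuous for pointwise convergence.
\end{lemma}

\begin{proof}
The functions $\widehat x$, for $x$ in a dense subset of $X_n$, separate the points of $K_n$. So $X_{n+1}$ and $X_n$ have the same density by the Stone--Weierstrass theorem.

Define complete contractions $u_n:X_n\to Y_n$ by $u_0=u$ and
\[
u_{n+1}(x,a)=\bigl(u_n(x),\ \chi\mapsto a(\chi\circ u_n)\bigr).
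\]
Then $u_{n+1}$ extends $u_n$, and we let $\cG(u)$ be the common extension. The algebraic assertions follow by induction. So does continuity. Indeed, given $a\in C(K_n,M_{n+1})$ and $\varepsilon>0$, compactness gives a finite $S\subset X_n$ and $\delta>0$ such that $\|a(\chi)-a(\chi')\|\le\varepsilon$ whenever $\chi,\chi'$ are within $\delta$ on $S$. If $u_n$ and $u_n'$ are within $\delta$ on $S$, then so are $\chi\circ u_n$ and $\chi\circ u'_n$ for every complete contraction $\chi:Y_n\to M_{n+1}$.
\end{proof}

\begin{lemma}\label{L:gurarij}
If $X$ is nuclear, then $\cG(X)$ is nuclear and Gurarij. Moreover, if $f:E\to\cG(X)$ is the embedding to be extended and $s:F\to X$ is a complete contraction extending $\pi_Xf$, then the extension $g$ can be chosen with $\pi_Xg=s$.
\end{lemma}

\begin{proof}
By \eqref{E:sum} each $X_n$ is nuclear, and hence so is $\cG(X)$. Let $E\subset F$ be finite-dimensional and $1$-exact, and let $f:E\to\cG(X)$ be an embedding. Fix a linear projection $P:F\to E$, a number $\delta>0$, and an injective complete contraction $\iota:F\to M_p$ with $\|\iota^{-1}\|_{cb}\le1+\delta$.

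Take $n\ge p$ so large that a basis of $f(E)$ is very close to $X_n$. Lemma \ref{L:basic}(1), applied to $id_{X_n}$, gives a complete contraction $r:\cG(X)\to X_n$ with $rf$ close to $f$. Applied to $rf$, it gives a complete contraction $g_0:F\to X_n$ with $\|g_0|_E-f\|_{cb}\le\delta$. If $s$ is given, replace the first coordinate of $g_0$ in \eqref{E:sum} by $s$. This changes $g_0|_E$ by at most $\delta$, so in either case
\[
\|g_0|_E-f\|_{cb}\le2\delta.
\]

Regard $\iota$ as a map into $M_{n+1}$. Extend $\iota f^{-1}$ to a complete contraction $\cG(X)\to M_{n+1}$, and let $\chi_0\in K_n$ be its restriction to $X_n$. Then $\chi_0$ lies in the open set
\[
U=\{\chi\in K_n:\|(\chi g_0-\iota)|_E\|_{cb}<3\delta\}.
\]
Choose a continuous $h:K_n\to[0,1]$ that vanishes off $U$ and has $h(\chi_0)=1$. Define a complete contraction $g_1:F\to X_{n+1}$ by
\[
g_1(x)=\bigl(g_0(x),\ (1-h)\,\widehat{g_0(x)}+h\,\iota(x)\bigr).
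\]
Evaluation at $\chi_0$ shows that $g_1$ is injective with $\|g_1^{-1}\|_{cb}\le1+\delta$. The choice of $U$ gives $\|(g_1-g_0)|_E\|_{cb}\le3\delta$. Therefore $g=g_1+(f-g_1)P$ extends $f$ and satisfies $\|g-g_1\|_{cb}\le5\delta\|P\|_{cb}$. For small $\delta$ it is the required extension. If $s$ is given, then $\pi_Xg=s+(\pi_Xf-s)P=s$.
\end{proof}

\subsection{The equivariant nuclear embedding theorem}

\begin{theorem}\label{T:nuclear}
Let $G$ be a topological group and let $X$ be a $G$-space of arbitrary density. The following statements are equivalent:
\begin{enumerate}
\item $X$ is nuclear;
\item there are a Gurarij $G$-space $Z$ of the same density as $X$, an equivariant embedding $\eta:X\to Z$, and an equivariant completely contractive projection of $Z$ onto $\eta(X)$.
\end{enumerate}
In (2) one can take $Z=\cG(X)$, $\eta=\eta_X$, and the projection $\eta_X\pi_X$, whose kernel is also Gurarij. If $X$ is separable, then $Z$ and this kernel are completely isometric to $\NG$.
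\end{theorem}

\begin{proof}
Suppose that $X$ is nuclear. Lemma \ref{L:functor} makes $\cG(X)$ a $G$-space for which $\eta_X$ and $\pi_X$ are equivariant. By Lemma \ref{L:gurarij} it is Gurarij, and the case $s=0$ shows that $\ker\pi_X$ is Gurarij. The last assertion is the uniqueness of $\NG$.

For the converse it suffices to see that any Gurarij space $Z$ is nuclear. Let $E\subset Z$ be nonzero and finite-dimensional, and regard it also as a subspace of $\NG$. Take complete contractions $\alpha:E\to M_q$ and $\beta:M_q\to\NG$ with $\|\beta\alpha-id_E\|\le\delta$. The inclusion $E\to Z$ extends to $g:E+\beta(M_q)\to Z$ with $\|g\|_{cb}\le1+\delta$. A completely contractive extension of $\alpha$ to $Z$, followed by $(1+\delta)^{-1}g\beta$, is within $2\delta$ of the identity on $\Ball(E)$.
\end{proof}

\section{Exact operator spaces}\label{S:exact}

\subsection{Actions of exact groups}\label{Sub:groups}

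In this section $G$ is a second countable locally compact group, with a left Haar measure and a proper left-invariant compatible metric $\dist$. By \cite[Theorem A]{BCL}, $G$ is exact if and only if it acts amenably on a compact Hausdorff space $\Omega$. By \cite[Proposition 2.2]{AD}, this means that for every compact $L\subset G$ and $\varepsilon>0$ there is a nonnegative $h\in C_c(\Omega\times G)$ with
\begin{equation}\label{E:amenable}
\int h(\omega,s)\,ds=1,\qquad\int|h(g\omega,gs)-h(\omega,s)|\,ds\le\varepsilon
\end{equation}
for all $\omega\in\Omega$ and $g\in L$. For the trivial group the next lemma goes back to \cite{KW} and \cite{EOR}. We combine an inductive construction of that kind with the usual averaging over an amenable action.

\begin{lemma}\label{L:exactgroup}
If $G$ is exact, then every separable $1$-exact $G$-space $X$ embeds equivariantly into a separable nuclear $G$-space.
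\end{lemma}

\begin{proof}
Let $L_1\subset L_2\subset\cdots$ be compact sets whose interiors cover $G$. Choose $h_n$ as in \eqref{E:amenable} for $L_n$ and $2^{-n}$, supported in $\Omega\times S_n$, where $S_n$ is compact and contains $1$. The functions $h_{n,s}=h_n(\cdot,s)$ and their translates generate a separable unital subalgebra of $C(\Omega)$. So we may assume that $\Omega$ is metrizable.

Let $(x_i)$ be dense in $X\subset B(H)$, and put $C_n=\{s^{-1}x_i:s\in S_n,\ i\le n\}$. Take $\varphi_n:X\to M_{q_n}$ and $\psi_n$ from Lemma \ref{L:basic}(2) for $C_n$ and $2^{-n}$. Let $\Sigma_n$ be the compact metrizable space of complete contractions $X\to M_{q_n}$. The space
\[
A_n=C(\Omega\times\Sigma_n,M_{q_n}),\qquad(ga)(\omega,\chi)=a(g^{-1}\omega,\chi\circ g),
\]
is a separable nuclear $G$-space. The formula $\alpha_n(x)(\omega,\chi)=\chi(x)$ defines an equivariant complete contraction $\alpha_n:X\to A_n$. Since $\psi_n\varphi_n\to id_X$ pointwise, $\alpha=(\alpha_n)$ embeds $X$ into $\prod_nA_n$.

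By Lemma \ref{L:basic}(1) there is a complete contraction $\gamma_n:B(H)\to A_{n+1}$ within $2^{-n}$ of $\alpha_{n+1}$ on $C_n$. Fix $\omega_0\in\Omega$, and define complete contractions $A_n\to A_{n+1}$ by
\[
\theta_n'(a)=\gamma_n\psi_n\bigl(a(\omega_0,\varphi_n)\bigr),\qquad
\theta_n(a)=\int h_{n,s}\cdot s\theta_n'(s^{-1}a)\,ds.
\]
The map $\theta'_n\alpha_n$ is within $2^{1-n}$ of $\alpha_{n+1}$ on $C_n$. Hence
\begin{equation}\label{E:coherent}
\|\theta_n\alpha_n(x_i)-\alpha_{n+1}(x_i)\|\le2^{1-n}\qquad(i\le n).
\end{equation}
Also $g\theta_n(a)-\theta_n(ga)=\int(gh_{n,s}-h_{n,gs})\cdot gs\theta'_n(s^{-1}a)\,ds$, so that
\begin{equation}\label{E:equivariant}
\|g\theta_n(a)-\theta_n(ga)\|\le2^{-n}\|a\|\qquad(g\in L_n).
\end{equation}

For $a\in\prod_nA_n$ set
\[
P_r(a)=(a_1,\dots,a_r,\theta_r(a_r),\theta_{r+1}\theta_r(a_r),\dots).
\]
The ranges $Y_r$ of the maps $P_r$ increase, and $Y_r$ is completely isometric to $A_1\oplus_\infty\cdots\oplus_\infty A_r$. So the closure $Y$ of their union is separable and nuclear. We have
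\[
\|a-P_r(a)\|\le\sum_{n\ge r}\|a_{n+1}-\theta_n(a_n)\|.
\]
Thus \eqref{E:coherent} gives $\alpha(X)\subset Y$. For $a\in Y_p$, $g\in L_p$, and $r\ge p$, \eqref{E:equivariant} gives $\|ga-P_r(ga)\|\le2^{1-r}\|a\|$. So the orbit map of any element of $\bigcup_pY_p$ is a locally uniform limit of continuous $Y$-valued maps. It follows that $Y$ is invariant and is a $G$-space.
\end{proof}

\subsection{Exact C*-algebras from graphs of large girth}\label{Sub:graphs}

The construction uses a pair of commuting representations, a supply of unitary matrices, and a sequence of graphs.

Let $\Lambda$ be the free product of nine groups of order two, with generators $s_1,\dots,s_9$. Define self-adjoint unitaries on $\ell_2(\Lambda)$ by $\lambda_t\delta_g=\delta_{s_tg}$ and $\rho_t\delta_g=\delta_{gs_t}$. Let $B$ be the C*-algebra generated by the $\lambda_t$, and $D$ the one generated by the $\lambda_t$ and the $\rho_t$. Let $l_t\delta_g=\delta_{s_tg}$ if the reduced word $g$ does not begin with $s_t$, and $l_t\delta_g=0$ otherwise. As in \cite{HP},
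\begin{equation}\label{E:split}
\lambda_t=l_t+l_t^*,\qquad\sum_tl_tl_t^*\le1.
\end{equation}

It is well known that $D$ is exact, and we recall the reason. Write $\rho_t=r_t+r_t^*$ in the same way, using the right end of the word. Modulo compact operators, $(l_t)$ and $(r_t)$ are Cuntz--Krieger families, so each generates a nuclear C*-algebra. These two algebras commute, because $l_t,l_t^*$ commute with $r_u,r_u^*$ on all words of length at least two. Hence the $l_t$, the $r_t$, and the compact operators generate a nuclear C*-algebra, and it contains $D$.

The next lemma is a form of the standard test for nonexactness by pairing unitaries with their conjugates; compare \cite{Pi}. We write $\tr$ for the normalized trace.

\begin{lemma}\label{L:unitaries}
For all $q,n\in\mathbb{N}$ there are $d\in\mathbb{N}$ and unitaries $u_1,\dots,u_n\in M_d$ such that
\[
\sum_{j\in J}|\tr(u_j^*\beta(a_j))|\le3\sqrt{|J|}\quad\text{and}\quad\sum_{j\in J}|\tr(u_j\beta(a_j))|\le3\sqrt{|J|}
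\]
for all $J\subset\{1,\dots,n\}$, all $a_j\in\Ball(M_q)$, and all complete contractions $\beta:M_q\to M_d$.
\end{lemma}

\begin{proof}
We may assume that $n\ge2$. The canonical generators $w_j$ of $C^*_r(\mathbb{F}_n)$ satisfy $\|\sum_{j\in J}a_j\otimes w_j\|\le2\sqrt{|J|}$ \cite[Proposition 1.1]{HP}. By \cite[Theorem B]{HT}, $C^*_r(\mathbb{F}_n)$ is a subalgebra of $\prod_dM_d/\bigoplus_dM_d$, with each $w_j$ represented by a sequence of unitaries. By compactness of $\Ball(M_q)^n$, some coordinate gives unitaries $v_j\in M_d$ with $\|\sum_{j\in J}a_j\otimes v_j\|\le3\sqrt{|J|}$ for all $J$ and all contractions $a_j$. The same bound holds for $\sum_{j\in J}\beta(a_j)\otimes v_j$.

Let $u_j$ be the entrywise conjugate of $v_j$. The vector state at $d^{-1/2}\sum_i\delta_i\otimes\delta_i$ sends $b\otimes v_j$ to $\tr(u_j^*b)$. Multiplying the $a_j$ by suitable scalars of modulus one gives the first inequality. The second is the first one for $a_j^*$ and the map $a\mapsto\beta(a^*)^*$.
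\end{proof}

Fix $\Delta=10^4$. Consider a finite nonempty simple graph in which each edge $e$ is oriented, from $e^-$ to $e^+$, and has a color $t(e)\in\{1,\dots,9\}$. We call it \emph{$k$-admissible} if the underlying unoriented graph has girth greater than $k$, and exactly $\Delta$ edges of each color leave each vertex. Every finite graph has an orientation in which in-degree and out-degree differ by at most one. So a graph with girth greater than $k$ and minimum degree at least $18\Delta$ has a $k$-admissible spanning subgraph.

Suppose that a $k$-admissible graph $\Gamma_k$ with vertex set $V_k$ is given for each $k\in\mathbb{N}$. Choose unitaries $u_e\in M_{d_k}$, indexed by the edges of $\Gamma_k$, by Lemma \ref{L:unitaries} with $q=k$. Put $p_t=(1+\rho_t)/2$ and
\[
U_e=p_{t(e)}\otimes1+(1-p_{t(e)})\otimes u_e\in D\otimes M_{d_k}.
\]
This is a unitary commuting with $B\otimes1$. On $H_k=\ell_2(V_k)\otimes\ell_2(\Lambda)\otimes\mathbb{C}^{d_k}$ define
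\[
b_t=1\otimes\lambda_t\otimes1,\qquad x_e=E_{e^+,e^-}\otimes U_e,
\]
where the $E_{v,w}$ are matrix units. For $v\in V_k$, list the operators $x_e$ with $e^+=v$ as $x^k_{v,1},x^k_{v,2},\dots$, and continue the list with zeros.

Let $I$ be a set with a map $i\mapsto k(i)$ into $\mathbb{N}$. We also write $b_t$ for the element of $\prod_{i\in I}B(H_{k(i)})$ all of whose coordinates are $b_t$. An \emph{edge field} is an element of this product whose $i$-th coordinate, for every $i$, is $c_ix_{e_i}$ for some $c_i\in[0,1]$ and some edge $e_i$ of $\Gamma_{k(i)}$.

\begin{lemma}\label{L:exact}
The C*-algebra generated by $b_1,\dots,b_9$ and any set of edge fields is exact.
\end{lemma}

\begin{proof}
Exactness passes to closures of directed unions, so we may assume that there are only $n$ edge fields. Partition $I$ into the sets $I_k=\{i:k(i)=k\}$ for $k<n$ and $I_\infty=\{i:k(i)\ge n\}$. Since exactness passes to finite sums and subalgebras, it is enough to treat each part. Over $I_k$ the generators belong to the exact C*-algebra
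\[
\ell_\infty(I_k)\otimes B(\ell_2(V_k))\otimes D\otimes M_{d_k}.
\]

Let $i\in I_\infty$. At most $n$ edges occur in the $i$-th coordinates, and they form a forest by the girth condition. Starting from a root in each component, choose unitaries $W_v$ for $v\in V_{k(i)}$ that commute with $B\otimes1$ and satisfy $W_{e^+}=U_eW_{e^-}$ along these edges. The unitary $W=\sum_vE_{v,v}\otimes W_v$ commutes with every $b_t$, and
\[
W^*x_eW=E_{e^+,e^-}\otimes1\otimes1
\]
for these edges. The matrix units that occur generate a unital $*$-algebra $Q_i$ of dimension at most $4n^2+1$. All the $Q_i$ embed into one matrix algebra $M_N$. So over $I_\infty$ the generators generate a copy of a subalgebra of the exact C*-algebra $\ell_\infty(I_\infty,M_N)\otimes B$.
\end{proof}

\subsection{An obstruction to nuclear embeddings}\label{Sub:obstruction}

Fix $\varepsilon_0=10^{-4}$, and let $N$ be an operator space. A \emph{splitting} of $(c_1,\dots,c_9)\in N^9$ consists of elements $y_t,z_t\in N$ such that the row $(y_t)_t$ and the column $(z_t)_t$ have norm at most one, and $\|c_t-y_t-z_t\|\le\varepsilon_0$ for every $t$. A set $S\subset N$ is \emph{$q$-approximable} if there is a complete contraction $\beta:M_q\to N$ such that each element of $S$ is within $\varepsilon_0$ of $\beta(\Ball(M_q))$. This property persists when $q$ increases. Complete contractions preserve splittings and $q$-approximability.

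Suppose that $N$ is nuclear. Then every compact subset of $\Ball(N)$ is $q$-approximable for some $q$. Moreover, if $\gamma:B\to N$ is a complete contraction, then $(\gamma(\lambda_t))_t$ has a splitting. To see this, extend $\gamma$ approximately to $B(\ell_2(\Lambda))$ by Lemma \ref{L:basic}(1), and take the images of $l_t$ and $l_t^*$ in \eqref{E:split}. These are the only consequences of nuclearity that we need.

\begin{lemma}\label{L:obstruction}
Fix $k$. For each $w\in V_k$ let $(y_{w,t},z_{w,t})_t$ be a splitting of $(b_t)_t$ in $B(H_k)$. Then for some $v\in V_k$ the set
\[
S_v=\{x_e,\ x_e^*,\ y_{e^-,t(e)}:e^+=v\}
\]
is not $k$-approximable in $B(H_k)$.
\end{lemma}

\begin{proof}
Let $\Phi_w:B(H_k)\to B(\ell_2(\Lambda))$ be the compression to the $(w,w)$ entry followed by $id\otimes\tr$. Put
\[
f_t(a)=\langle a\delta_1,\delta_{s_t}\rangle-\langle a\delta_{s_t},\delta_1\rangle,\qquad c(w,t)=|f_t(\Phi_w(y_{w,t}))|.
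\]
We assume that every $S_v$ is $k$-approximable, and estimate $\sum_ec(e^-,t(e))$ in two ways.

\emph{The lower bound.} Fix $w$. The operators $y_t=\Phi_w(y_{w,t})$ and $z_t=\Phi_w(z_{w,t})$ form a splitting of $(\lambda_t)_t$. Hence
\[
1=\langle\lambda_t\delta_1,\delta_{s_t}\rangle\le\varepsilon_0+c(w,t)+\|y_t^*\delta_1\|+\|z_t\delta_1\|.
\]
Both $\sum_t\|y_t^*\delta_1\|^2$ and $\sum_t\|z_t\delta_1\|^2$ are at most one. By the Cauchy--Schwarz inequality, $\sum_tc(w,t)\ge9-9\varepsilon_0-6\ge2$. Admissibility now gives
\begin{equation}\label{E:lower}
\sum_ec(e^-,t(e))\ge2\Delta|V_k|.
\end{equation}

\emph{Approximating products.} Fix $v$, and let $\beta=W_1^*\sigma(\cdot)W_2$ witness that $S_v$ is $k$-approximable. The map $\widetilde\beta=W_2^*\sigma(\cdot)W_1$ is also a complete contraction on $M_k$. Let $e^+=v$, and write $x=x_e$ and $y=y_{e^-,t(e)}$. Choose contractions $a,a',a''\in M_k$ whose images under $\beta$ are within $\varepsilon_0$ of $x,x^*,y$ respectively.

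Let $\xi,\zeta$ be unit vectors in the range $H_{k,v}=\delta_v\otimes\ell_2(\Lambda)\otimes\mathbb{C}^{d_k}$ of the partial isometry $x$. The numbers
\[
\langle W_2x^*\xi,\sigma(a^*)W_1\xi\rangle=\langle\beta(a)x^*\xi,\xi\rangle,\qquad
\langle\sigma(a')W_2\zeta,W_1x^*\zeta\rangle=\langle\beta(a')\zeta,x^*\zeta\rangle
\]
have real part at least $1-\varepsilon_0$. All the vectors involved have norm at most one, so
\[
\|W_2x^*\xi-\sigma(a^*)W_1\xi\|\le\sqrt{2\varepsilon_0},\qquad\|W_1x^*\zeta-\sigma(a')W_2\zeta\|\le\sqrt{2\varepsilon_0}.
\]
Also $\langle xyx^*\xi,\zeta\rangle$ is within $\varepsilon_0$ of $\langle\sigma(a'')W_2x^*\xi,W_1x^*\zeta\rangle$. For the contraction $a_e=(a')^*a''a^*$ we conclude that
\begin{equation}\label{E:product}
|\langle(x_eyx_e^*-\widetilde\beta(a_e))\xi,\zeta\rangle|\le\varepsilon_0+2\sqrt{2\varepsilon_0}<0.03.
\end{equation}

\emph{The upper bound.} Keep $v$ fixed, and fix a color $t$. The vectors $\xi_\pm=(\delta_1\pm\delta_{s_t})/\sqrt2$ satisfy $p_t\xi_+=\xi_+$ and $p_t\xi_-=0$, and
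\[
f_t(a)=\langle a\xi_-,\xi_+\rangle-\langle a\xi_+,\xi_-\rangle.
\]
For $w\in V_k$ let $J_{w,\pm}:\mathbb{C}^{d_k}\to H_k$ be the isometries $\zeta\mapsto\delta_w\otimes\xi_\pm\otimes\zeta$. Let $e$ be an edge of color $t$ from $w$ to $v$, and let $y=y_{w,t}$. Then $x_e^*J_{v,+}=J_{w,+}$ and $x_e^*J_{v,-}=J_{w,-}u_e^*$. Consequently
\begin{align*}
f_t(\Phi_w(y))&=\tr(J_{w,+}^*yJ_{w,-})-\tr(J_{w,-}^*yJ_{w,+})\\
&=\tr(u_eJ_{v,+}^*x_eyx_e^*J_{v,-})-\tr(u_e^*J_{v,-}^*x_eyx_e^*J_{v,+}).
\end{align*}
By \eqref{E:product},
\[
c(e^-,t)\le|\tr(u_eJ_{v,+}^*\widetilde\beta(a_e)J_{v,-})|+|\tr(u_e^*J_{v,-}^*\widetilde\beta(a_e)J_{v,+})|+0.06.
\]
The complete contractions $J_{v,\pm}^*\widetilde\beta(\cdot)J_{v,\mp}:M_k\to M_{d_k}$ do not depend on $e$. If $n(v,t)$ is the number of edges of color $t$ entering $v$, Lemma \ref{L:unitaries} yields
\[
\sum_{e^+=v,\ t(e)=t}c(e^-,t)\le6\sqrt{n(v,t)}+0.06\,n(v,t).
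\]
For each $t$ we have $\sum_vn(v,t)=\Delta|V_k|$, and hence $\sum_v\sqrt{n(v,t)}\le\sqrt\Delta\,|V_k|$. Summing over $v$ and $t$, we obtain
\[
\sum_ec(e^-,t(e))\le(54\sqrt\Delta+0.54\,\Delta)|V_k|=1.08\,\Delta|V_k|.
\]
This contradicts \eqref{E:lower}.
\end{proof}

\subsection{The nonseparable exact embedding problem}\label{Sub:aleph1}

\begin{theorem}\label{T:aleph1}
There is a unital exact C*-algebra $A\subset B(\ell_2)$ of density $\aleph_1$ that has no completely isometric embedding into a nuclear operator space. In particular $A$ embeds into no nuclear C*-algebra and into no Gurarij operator space.
\end{theorem}

\begin{proof}
There are finite $18\Delta$-regular graphs of arbitrarily large girth \cite{ES}. So we can choose $k$-admissible graphs $\Gamma_k$ with all degrees at most $18\Delta$. Let $I$ be the countable set of pairs $(k,f)$, where $f:\mathbb{R}\to V_k$ is a step function with finitely many jumps, all at rational points. Fix $T\subset\mathbb{R}$ of cardinality $\aleph_1$. For $\tau\in T$ and $j\le18\Delta$ define an edge field by
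\[
x_{\tau,j}(k,f)=x^k_{f(\tau),j}.
\]
Let $A$ be generated by these fields and the $b_t$. It is unital, has density at most $\aleph_1$, and acts on a separable Hilbert space. It is exact by Lemma \ref{L:exact}.

Suppose that $A$ is a subspace of a nuclear operator space $N$. Choose a splitting $(y_t,z_t)_t$ of $(b_t)_t$ in $N$. For each $\tau\in T$ the finite set
\[
F_\tau=\{x_{\tau,j},\ x_{\tau,j}^*,\ y_t:j\le18\Delta,\ t\le9\}
\]
is $q$-approximable for some $q$. As $T$ is uncountable, there is a $k$ such that infinitely many $F_\tau$ are $k$-approximable. Choose distinct such indices $\tau_v$ for $v\in V_k$, and a step function $f$ with $f(\tau_v)=v$.

Extend the coordinate map of $A$ at $(k,f)$ to a complete contraction $\Psi:N\to B(H_k)$. Use the splitting $(\Psi(y_t),\Psi(z_t))_t$ at every vertex. Then each $S_v$ is contained in $\Psi(F_{\tau_v})$, and so is $k$-approximable. This contradicts Lemma \ref{L:obstruction}. Finally $A$ is not separable, since it does not embed into $\NG$.
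\end{proof}

\subsection{The equivariant exact \texorpdfstring{$\NG$}{NG}-embedding theorem}\label{Sub:exact}

We now find admissible graphs in every nonexact group. The method is random sparsification followed by deletion of short cycles. It goes back to Erd\H{o}s, and Kun \cite{Ku} used random sparsification to find Lipschitz subgraphs of large girth in expanders.

A metric space whose balls of each radius have bounded cardinality has \emph{property A} if the following holds. For all $R_0,\varepsilon>0$ there are probability measures $\mu_z$, supported within a fixed distance of $z$, with $\|\mu_z-\mu_{z'}\|_1\le\varepsilon$ whenever $\dist(z,z')\le R_0$. Let $Z$ be a maximal subset of $G$ with pairwise distances at least $2$. Its balls of each radius have bounded cardinality, by comparison of Haar measures. We use two known results.
\begin{itemize}
\item If $G$ is not exact, then $Z$ does not have property A; see \cite[Theorem A and \S 2]{BCL} and \cite[Corollary 2.9]{DL}.
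\item If a graph of bounded degree, connected or not, does not have property A, then there is $\varepsilon\in(0,1)$ with the following property. For every $K$ the graph has a finite nonempty subgraph in which each set $E$ of at most $K$ vertices is joined to its complement by at least $\varepsilon|E|$ edges. This is Elek's theorem \cite[Theorem 1]{El}, which builds on \cite{Sa}.
\end{itemize}

\begin{lemma}\label{L:girth}
If $G$ is not exact, there is $R>0$ such that, for every $k$, some $k$-admissible graph has its vertices in $Z$ and has adjacent vertices at distance at most $R$.
\end{lemma}

\begin{proof}
Let $R_0$ witness the failure of property A, and join distinct points of $Z$ at distance at most $R_0$. This graph has degrees at most some $m$, and does not have property A. Let $\varepsilon$ be given by Elek's theorem. Put $\varrho=1-\varepsilon^2/(4m^2)$ and $M=36\Delta+1$, and choose $n$ with $M\varrho^n\le1/2$. We show that $R=nR_0$ works.

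Given $k$, take the finite subgraph corresponding to $K=(m+1)^{nk}$. Let $V$ be its vertex set and $\mathcal{L}$ its Laplacian. The matrix $P=1-\mathcal{L}/(2m)$ is symmetric, stochastic, and positive semidefinite. Let $\phi$ be a real function supported on at most $K$ vertices. Applying the isoperimetric bound to the level sets of $\phi^2$, and then the Cauchy--Schwarz inequality, we get
\[
\varepsilon\|\phi\|^2\le\sum_{\{v,w\}\text{ edge}}|\phi(v)^2-\phi(w)^2|\le\langle\mathcal{L}\phi,\phi\rangle^{1/2}(2m)^{1/2}\|\phi\|.
\]
So the compression of $P$ to any set of at most $K$ vertices has norm at most $\varrho$. Balls of radius $nk$ in the subgraph are such sets. Hence $P^j(v,w)\le\varrho^j$ for all $j\le nk$ and all $v,w\in V$.

Form a random graph on $V$ by joining distinct $v,w$ independently with probability $MP^n(v,w)\le1/2$. Joined vertices have distance at most $R$. The expected number of edges is
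\[
\frac M2\sum_v(1-P^n(v,v))\ge\Bigl(\frac M2-\frac14\Bigr)|V|.
\]
The expected number of cycles of length at most $k$ is at most
\[
\sum_{j=3}^kM^j\sum_vP^{nj}(v,v)\le|V|\sum_{j\ge3}2^{-j}=\frac{|V|}4.
\]
For some outcome, deleting an edge from each such cycle therefore leaves at least $18\Delta|V|$ edges. Successive removal of vertices of degree less than $18\Delta$ cannot exhaust this graph. It ends with a graph of minimum degree at least $18\Delta$ and girth greater than $k$, which has a $k$-admissible subgraph.
\end{proof}

\begin{theorem}\label{T:exact}
For a second countable locally compact group $G$ the following statements are equivalent:
\begin{enumerate}
\item $G$ is exact;
\item every separable $1$-exact $G$-space embeds equivariantly into $\NG$, for some continuous action of $G$ on $\NG$;
\item every separable unital exact C*-algebra with a continuous action of $G$ by $*$-automorphisms embeds equivariantly into a nuclear $G$-space.
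\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{L:exactgroup} and Theorem \ref{T:nuclear} give (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. Suppose that $G$ is not exact. Take $R$ and graphs $\Gamma_k$ from Lemma \ref{L:girth}. Their degrees have a common bound $L$. Let $I=\mathbb{N}\times G$, and for $j\le L$ put
\[
x_j(k,g)=\sum_{v\in V_k}\max\{0,1-\dist(g,v)\}\,x^k_{v,j}.
\]
At most one term is nonzero, so $x_j$ is an edge field. Let $G$ act on $\prod_{(k,g)}B(H_k)$ by $(hx)(k,g)=x(k,gh)$. This action fixes the $b_t$ and preserves the set of edge fields. Moreover $\|hx_j-x_j\|\le2\dist(h,1)$. So the $b_t$ and the $hx_j$ generate a separable unital C*-algebra $A$ on which $G$ acts continuously. It is exact by Lemma \ref{L:exact}.

Suppose that $A$ is contained equivariantly in a nuclear $G$-space $N$. Choose a splitting $(y_t,z_t)_t$ of $(b_t)_t$ in $N$. The compact set
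\[
S=\{x_j,\ x_j^*,\ hy_t:j\le L,\ t\le9,\ \dist(h,1)\le R\}
\]
is $k$-approximable for some $k$, and so are all its translates. Extend the coordinate map of $A$ at $(k,1)$ to a complete contraction $\Psi:N\to B(H_k)$.

For $w\in V_k\subset G$, the operators $y_{w,t}=\Psi(wy_t)$ and $z_{w,t}=\Psi(wz_t)$ form a splitting of $(b_t)_t$. For $v\in V_k$ we have $\Psi(vx_j)=x^k_{v,j}$ and $\Psi(vx_j^*)=(x^k_{v,j})^*$. If $w$ is adjacent to $v$, then $wy_t=v(v^{-1}w)y_t\in vS$. Thus $S_v\subset\Psi(vS)$ is $k$-approximable for every $v$. This contradicts Lemma \ref{L:obstruction}, so (3) fails.
\end{proof}

Nonexact countable groups exist \cite{Os}. Hence there is a separable $1$-exact space for which the action of the automorphism group does not extend to $\NG$ under any embedding, even discontinuously. The extension theorems of \cite{BY} and \cite{L16} therefore hold for all separable nuclear spaces, but not for all separable $1$-exact ones.

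Theorem \ref{T:exact} also has a purely C*-algebraic consequence: a countable group $G$ is exact if and only if each action of $G$ on a separable unital exact C*-algebra $A$ embeds into an action on $\mathcal{O}_2$. The known direction follows by embedding the exact algebra $A\rtimes_rG$ unitally into $\mathcal{O}_2$.

\subsection{Universal targets}\label{Sub:universal}

The proof of the first part below is a diagonalization along a tree. It is in the style of Shelah's nonuniversality arguments; compare \cite{GrS} for locally finite groups.

\begin{theorem}\label{T:universal}\leavevmode
\begin{enumerate}
\item For every $1$-exact operator space $Z$ of density $\kappa$, some nuclear C*-algebra of density at most $\kappa^{\aleph_0}$ does not embed into $Z$. So if $\kappa=\kappa^{\aleph_0}$, there is no universal nuclear or exact C*-algebra or operator space of density $\kappa$, where exact operator space means $1$-exact.
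\item Let $G$ be second countable and locally compact. If $G$ is compact, there is one action on $\NG$ of which every separable nuclear $G$-space is an equivariant completely contractive retract. Otherwise no separable $G$-space contains all separable nuclear $G$-spaces equivariantly.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) For each $n$ take unitaries $u_{n,1},\dots,u_{n,16}\in M_{d_n}$ from Lemma \ref{L:unitaries} with $q=n$. Put $u_j=(u_{n,j})_n\in\Pi=\prod_nM_{d_n}$. For every complete contraction $T:Z\to\Pi$, some $u_j$ lies outside $T(\Ball(Z))$. Otherwise Lemma \ref{L:basic}(2) and Wittstock's theorem give a complete contraction $\beta:M_q\to\Pi$ and contractions $a_j$ with $\|\beta(a_j)-u_j\|\le1/8$. In the $q$-th coordinate, Lemma \ref{L:unitaries} would then give $14\le12$.

Let $\mathcal{E}_n$ be the set of embeddings $M_{d_n}\to Z$. It has cardinality at most $\kappa^{\aleph_0}$, and we are done if it is empty. Fix a completely contractive left inverse $T_\phi$ of each $\phi\in\mathcal{E}_n$. For $\nu=(\phi_n)\in\prod_n\mathcal{E}_n$ let $T_\nu=(T_{\phi_n})_n:Z\to\Pi$, and choose $j(\nu)$ with $u_{j(\nu)}\notin T_\nu(\Ball(Z))$.

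To each finite sequence $s=(\phi_1,\dots,\phi_{n-1})$ with $n\ge1$ and $\phi_i\in\mathcal{E}_i$, attach a copy $M_s$ of $M_{d_n}$. Let $w_\nu\in\prod_sM_s$ have coordinate $u_{n,j(\nu)}$ at the initial segment of $\nu$ of length $n-1$, for each $n$, and zero elsewhere. Let $A$ be generated by $\bigoplus_sM_s$ and all the $w_\nu$. Its density is at most $\kappa^{\aleph_0}$. Modulo $\bigoplus_sM_s$ the $w_\nu$ are normal and pairwise orthogonal. So the quotient is abelian and $A$ is nuclear.

Suppose that $f:A\to Z$ is an embedding. Define $\nu=(\phi_n)$ recursively by letting $\phi_n$ be the restriction of $f$ to $M_{(\phi_1,\dots,\phi_{n-1})}$. Let $w_n$ be the component of $w_\nu$ in this summand. Then $\|w_n\pm(w_\nu-w_n)\|=1$, and $T_{\phi_n}f(w_n)=u_{n,j(\nu)}$ is an extreme point of $\Ball(M_{d_n})$. It follows that $T_{\phi_n}f(w_\nu-w_n)=0$ for every $n$. Thus $T_\nu f(w_\nu)=u_{j(\nu)}$, a contradiction.

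(2) Let $G$ be compact. The space $Y=C(G,\NG)$, with left translation, is a separable nuclear $G$-space. Given a separable nuclear $G$-space $X$, take an embedding $\eta:X\to\NG$ with a completely contractive left inverse $\pi$. The maps
\[
x\mapsto\bigl(g\mapsto\eta(g^{-1}x)\bigr),\qquad a\mapsto\int g\pi(a(g))\,dg,
\]
with normalized Haar measure, make $X$ an equivariant retract of $Y$. So the action on $\cG(Y)\cong\NG$ is as required.

Let $G$ be noncompact, and let $U$ be its closed unit ball. Choose $g_n$ recursively so that $Ug_n\cap g_mU=\emptyset$ for $m\ne n$. For nonempty $J\subset\mathbb{N}$ put
\[
\phi(g)=\max\{0,1-\dist(g,1)\},\qquad\phi_J(g)=\sup_{n\in J}\phi(g_n^{-1}g).
\]
The right translates of $\phi$ and $\phi_J$ generate a separable abelian C*-algebra with a continuous action of $G$. The norm $\|\phi+g_n\phi_J\|$ is $2$ for $n\in J$, and at most $1$ otherwise. If all these algebras embed equivariantly into $Z$, the images of the pairs $(\phi,\phi_J)$ form an uncountable $1$-separated subset of $Z\oplus_1Z$. So $Z$ is not separable.
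\end{proof}

\section{Operator systems}\label{S:systems}

\subsection{Background on operator systems}

For operator systems we replace complete contractions by unital completely positive (ucp) maps, and embeddings by unital complete isometries. Groups act by unital complete isometries. Making this replacement in the definitions of $1$-exactness and nuclearity gives the same notions as before; see \cite[\S 5]{KPTT} and \cite[Theorem 3.5]{HaP}. A \emph{Gurarij operator system} is defined like a Gurarij operator space, with $E\subset F$ operator systems and with a unital embedding of $E$. There is a unique separable one, denoted by $\GS$. It is nuclear and contains all separable $1$-exact operator systems \cite{L14}.

\subsection{The \texorpdfstring{$\GS$}{GS}-embedding theorems}

\begin{theorem}\label{T:systems}\leavevmode
\begin{enumerate}
\item Let a topological group act continuously on an operator system $X$. Then $X$ is nuclear if and only if it embeds equivariantly, as the range of an equivariant ucp projection, into a Gurarij operator system of the same density with a continuous action. This system can be chosen functorially, and it is $\GS$ when $X$ is separable.
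\item A second countable locally compact group is exact if and only if each of its continuous actions on a separable $1$-exact operator system embeds into a continuous action on $\GS$.
\item Some $1$-exact operator system of density $\aleph_1$ embeds into no nuclear operator system. If $\kappa=\kappa^{\aleph_0}$, there is no universal nuclear or $1$-exact operator system of density $\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{L:basic} holds for ucp maps, with Arveson's extension theorem in place of Wittstock's. In its second part one does not rescale $\iota^{-1}$. Instead one uses that a unital self-adjoint map into $B(H)$ of cb norm at most $1+\delta$ is within $2\delta$ of a ucp map \cite[Appendix B]{BO}.

In the construction of $\cG(X)$, let $K_n$ consist of the ucp maps. Lemma \ref{L:functor} is unchanged. In Lemma \ref{L:gurarij}, embed $M_p$ into $M_{n+1}$ by $a\mapsto a\oplus\tr(a)1$, and take $P$ self-adjoint. Then $g_0$ and $g_1$ are ucp, and $g$ is unital and self-adjoint. The proof of Theorem \ref{T:nuclear}, with $\GS$ in place of $\NG$, shows that a Gurarij operator system is nuclear as an operator space, and hence as an operator system. This proves (1).

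In Lemma \ref{L:exactgroup}, let $\Sigma_n$ consist of the ucp maps. The maps $\theta_n$ are then ucp, by the normalization in \eqref{E:amenable}. So $Y$ is a nuclear operator system and $\alpha$ is unital. Together with (1), this gives the forward implication of (2).

The remaining assertions follow from the C*-algebras of Theorems \ref{T:exact}, \ref{T:aleph1}, and \ref{T:universal}(1), after adjoining a unit to the last one.
\end{proof}

\begin{thebibliography}{KPTT13}

\bibitem[AD02]{AD} C. Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their C*-algebras}, Trans. Amer. Math. Soc. \textbf{354} (2002), 4153--4178.

\bibitem[BY14]{BY} I. Ben Yaacov, \emph{The linear isometry group of the Gurarij space is universal}, Proc. Amer. Math. Soc. \textbf{142} (2014), 2459--2467.

\bibitem[BCL17]{BCL} J. Brodzki, C. Cave, and K. Li, \emph{Exactness of locally compact groups}, Adv. Math. \textbf{312} (2017), 209--233.

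\bibitem[BO08]{BO} N. P. Brown and N. Ozawa, \emph{C*-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[DL15]{DL} S. Deprez and K. Li, \emph{Property A and uniform embedding for locally compact groups}, J. Noncommut. Geom. \textbf{9} (2015), 797--819.

\bibitem[EOR01]{EOR} E. G. Effros, N. Ozawa, and Z.-J. Ruan, \emph{On injectivity and nuclearity for operator spaces}, Duke Math. J. \textbf{110} (2001), 489--521.

\bibitem[ER00]{ER} E. G. Effros and Z.-J. Ruan, \emph{Operator spaces}, Oxford Univ. Press, 2000.

\bibitem[Ele21]{El} G. Elek, \emph{Uniform local amenability implies Property A}, Proc. Amer. Math. Soc. \textbf{149} (2021), 2573--2577.

\bibitem[ES63]{ES} P. Erd\H{o}s and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

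\bibitem[FHV20]{FHV} I. Farah, I. Hirshberg, and A. Vignati, \emph{The Calkin algebra is $\aleph_1$-universal}, Israel J. Math. \textbf{237} (2020), 287--309.

\bibitem[GS83]{GrS} R. Grossberg and S. Shelah, \emph{On universal locally finite groups}, Israel J. Math. \textbf{44} (1983), 289--302.

\bibitem[HP93]{HP} U. Haagerup and G. Pisier, \emph{Bounded linear operators between C*-algebras}, Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem[HT05]{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005), 711--775.

\bibitem[HP11]{HaP} K. H. Han and V. I. Paulsen, \emph{An approximation theorem for nuclear operator systems}, J. Funct. Anal. \textbf{261} (2011), 999--1009.

\bibitem[KPTT13]{KPTT} A. S. Kavruk, V. I. Paulsen, I. G. Todorov, and M. Tomforde, \emph{Quotients, exactness, and nuclearity in the operator system category}, Adv. Math. \textbf{235} (2013), 321--360.

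\bibitem[KP00]{KP} E. Kirchberg and N. C. Phillips, \emph{Embedding of exact C*-algebras in the Cuntz algebra $\mathcal{O}_2$}, J. Reine Angew. Math. \textbf{525} (2000), 17--53.

\bibitem[KW98]{KW} E. Kirchberg and S. Wassermann, \emph{C*-algebras generated by operator systems}, J. Funct. Anal. \textbf{155} (1998), 324--351.

\bibitem[Kun13]{Ku} G. Kun, \emph{Expanders have a spanning Lipschitz subgraph with large girth}, arXiv:1303.4982.

\bibitem[Lup14]{L14} M. Lupini, \emph{A universal nuclear operator system}, arXiv:1412.0281.

\bibitem[Lup15]{L15} M. Lupini, \emph{Operator space and operator system analogs of Kirchberg's nuclear embedding theorem}, arXiv:1502.05966.

\bibitem[Lup16]{L16} M. Lupini, \emph{Uniqueness, universality, and homogeneity of the noncommutative Gurarij space}, Adv. Math. \textbf{298} (2016), 286--324.

\bibitem[Lup18]{L18} M. Lupini, \emph{Fra\"{\i}ss\'e limits in functional analysis}, Adv. Math. \textbf{338} (2018), 93--174.

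\bibitem[Oik06]{Oi} T. Oikhberg, \emph{The non-commutative Gurarii space}, Arch. Math. (Basel) \textbf{86} (2006), 356--364.

\bibitem[Osa20]{Os} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem[Pau02]{Pa} V. I. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge Univ. Press, 2002.

\bibitem[Pis95]{Pi} G. Pisier, \emph{Exact operator spaces}, Ast\'erisque \textbf{232} (1995), 159--186.

\bibitem[R{\o}r02]{Ro} M. R{\o}rdam, \emph{Classification of nuclear, simple C*-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.

\bibitem[Sak14]{Sa} H. Sako, \emph{Property A and the operator norm localization property for discrete metric spaces}, J. Reine Angew. Math. \textbf{690} (2014), 207--216.

\end{thebibliography}

\end{document}
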